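\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{\textbf{A positive measure set of exponentially accelerated motions in a smooth convex billiard}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a particle reflected elastically inside a strictly convex planar domain whose boundary moves periodically. We construct $C^\infty$ motions of the boundary, arbitrarily close to a circle at rest, for which the energy grows exponentially in time on a set of initial conditions of infinite Lebesgue measure. For smooth convex tables, exponential growth had been proved only on null sets. The proof starts from the generating function of the impact map and drives the particles around a closed loop of invariant sets with prescribed rotation numbers. The rate of growth is computed from Mather's minimal action.
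\end{abstract}

\section{Introduction}

A point particle moves freely in a convex region of the plane and is reflected elastically by the boundary, which is infinitely heavy and changes its shape periodically in time. Every impact modifies the energy. The question, going back to Fermi and Ulam, is whether these modifications can add up. One may ask for a single motion whose energy tends to infinity, or for a set of such motions of positive Lebesgue measure. Only the second kind of acceleration is felt by a gas of particles, and it is the one treated here.

\smallskip
Between two walls in smooth periodic motion the energy is always bounded \cite{LL}, and the same is true in a breathing circle \cite{OP}. In dimension one, escaping sets of infinite measure are known in the presence of gravity \cite{Pu} or when the velocity of the wall has a jump \cite{SD}. For planar tables the growth is at most exponential \cite{GRT12}. Gelfreich and Turaev \cite{GT} obtained exponentially accelerated orbits from a horseshoe of the frozen billiards, but these orbits form a null set. Dettmann, Fain and Turaev \cite{DFT} constructed an orbit with unbounded energy in tables close to ellipses. On the basis of stochastic models and numerical experiments, Gelfreich, Rom-Kedar and Turaev \cite{GRT14} and Batisti\'c \cite{Ba} conjectured that elliptic islands of the frozen billiards accelerate whole ensembles exponentially. The closest rigorous results are those of Zhou \cite{Zh} and of Karagulyan and Zhou \cite{KZ} on rectangles with moving slits. There the horizontal speed is fixed in resonance with the period, so that the accelerated orbits have positive measure in a reduced phase space of dimension two and measure zero in the full one. The construction of accelerators with a positive measure set of exponentially accelerated orbits is singled out as a challenge in the introduction of \cite{KZ}. To our knowledge no billiard with smooth boundary was known to have this property.

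\smallskip
We show that such billiards exist, that they can be strictly convex, and that the motion of the boundary can be as small as we please in the $C^\infty$ topology. The accelerated set is large. The initial conditions with speed at most $R$ have measure of order $R^2$; given $a>0$, we can make the accelerated ones among them have measure at least $cR^{2-a}$. On all of them the speed is multiplied in each period, asymptotically, by the same explicit factor $\Lambda>1$. The precise statement is Theorem \ref{main}.

\smallskip
Our description of the impacts parallels the treatment of the bouncing ball by Mar\`o \cite{Ma}, which builds on \cite{KO}. There the impact times are the variables of a generating function, the energy is the conjugate variable, and fast motions are selected by prescribing the rotation number of an Aubry--Mather set. A fixed rotation number gives a bounded motion. We use the same kind of generating function, and let the rotation number of the frozen billiard go around a loop. The loop has four sides. On two of them the table is a varying ellipse, and the particles follow invariant curves whose rotation number passes from one rational value to another. On the other two we break the rational invariant curve into a chain of islands, which captures the particles and holds their rotation number fixed while the table is deformed. The conserved quantities are different on the four sides, and the speed does not return to its initial value.

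Several ingredients are classical. Transport in a resonance is the principle of the synchrotron, and capture into resonance in slowly perturbed billiards was analysed by Itin and Neishtadt \cite{IN03,IN12}. Proposition \ref{ell} is a version of Arnold's theorem on passage through resonances \cite{Ar}, and Proposition \ref{cross} belongs to the theory of separatrix crossing \cite{Ne,CET}. We prove both in the form that we need. The new difficulty is to repeat the cycle infinitely many times. Since volume is preserved, an ensemble that has reached speed $v$ fills only a fraction $v^{-2}$ of the available phase space, and an exceptional set of small probability could contain all of it. Two facts overcome this. The loop contracts the ensemble towards the invariant curve from which it started, and the exceptional set of one cycle can be made to have absolute measure $O(v^{-1/2})$.

\smallskip
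Section 2 describes the impact map and its generating function, and Section 3 contains the construction. Consequences for a gas of particles, and the coexistence with bounded motions, are collected in Corollary \ref{cr}. Our tables are specially designed, and we make no claim about generic ones.

\section{Statement of the problem}

Let $\T=\R/\mathbb{Z}$. A \emph{table} is a map $\gamma\in C^\infty(\T\times\R,\R^2)$, $1$-periodic in $t$, such that each $\gamma(\cdot,t)$ is a regular counterclockwise parametrization of a simple closed curve of positive curvature. We call $\Omega_t$ the domain bounded by this curve. The particle has position $X\in\Omega_t$ and velocity $u$, constant between impacts. At an impact at $\gamma(s,t)$ the relative velocity $u-\gamma_t$ is reflected in the tangent line. A motion is \emph{complete} if it is defined for all $t\ge0$, its impacts are transversal and their times do not accumulate.

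The quantities
$$
p=u\cdot\gamma_s,\qquad E=\tfrac12|u|^2-u\cdot\gamma_t
$$
have the same value before and after the reflection. So an impact is described by $(s,p,t,E)$, see also \cite{KMOP}. Let $S$ be the map that sends an impact to the next one, whose coordinates we denote by primes. Differentiating the action of a free flight,
$$
h(s,t,s',t')=\frac{|\gamma(s',t')-\gamma(s,t)|^2}{2(t'-t)},
$$
we see that $h$ is a generating function:
\begin{equation}\label{exact}
S^*\lambda-\lambda=dh,\qquad \lambda=p\,ds-E\,dt .
\end{equation}
For large energies we use the variables
$$
v=\sqrt{2E}=|u|+O(1),\qquad r=p/v,\qquad z=(s,r),
$$
in which $\lambda=v\alpha-\frac12v^2dt$ with $\alpha=r\,ds$. By \eqref{exact}, $S$ preserves the measure
\begin{equation}\label{meas}
ds\,dp\,dt\,dE=v^2\,dz\,dt\,dv .
\end{equation}
The form $\lambda$ is the restriction to the wall of the Poincar\'e--Cartan form $u\cdot dX-\frac12|u|^2dt$. Hence the map sending an initial condition to its $n$-th impact carries the Lebesgue measure of $\Omega_0\times\R^2$ to \eqref{meas}.

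Let $f_t$ be the billiard map of the frozen domain $\Omega_t$, defined for $|r|<|\gamma_s|$, and let $\ell(z,t)$ be the length of the chord issued from $z$. We write $f(z,t)=(f_t(z),t)$.

\begin{lemma}\label{exp}
On a compact subset of $\{|r|<|\gamma_s(s,t)|\}$ and for $v$ large, $S$ is well defined and
\begin{equation}\label{map}
\begin{split}
z'&=f_t\bigl(z+v^{-1}Y(z,t)\bigr)+v^{-2}R_1,\\
t'&=t+v^{-1}\ell(z,t)+v^{-2}R_2,\\
v'&=v+b(z,t)+v^{-1}R_3,
\end{split}
\end{equation}
where the $R_i$ are smooth in $(z,t,1/v)$ up to $1/v=0$. Here $-b$ is the derivative of $|\gamma(s',t)-\gamma(s,t)|$ with respect to $t$ at fixed $s,s'$, and
\begin{equation}\label{frozen}
f^*\alpha-\alpha=d\ell+b\,dt
\end{equation}
as forms in $(z,t)$. If $\gamma$ depends on $t$ through a vector of parameters $c(t)$, then $Y$ and $b$ are linear in $\dot c$, with coefficients smooth in $(z,c)$.
\end{lemma}

\begin{proof}
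Put $\bar u=u/v$ and $t'=t+\tau/v$. The flight is determined by
$$
\bar u\cdot\gamma_s=r,\qquad |\bar u|^2-\tfrac2v\,\bar u\cdot\gamma_t=1,\qquad \gamma(s',t+\tau/v)=\gamma(s,t)+\tau\bar u,
$$
with $\bar u$ pointing inwards. For $1/v=0$ these are the equations of the frozen billiard. The frozen chord is transversal to the boundary at its ends and interior elsewhere. So the implicit function theorem gives $\bar u,s',\tau$ as smooth functions of $(z,t,1/v)$, and there is no earlier impact. Moreover
$$
v'=v\Bigl(1-\tfrac2v\,\bar u\cdot\bigl(\gamma_t(s',t')-\gamma_t(s,t)\bigr)\Bigr)^{1/2},\qquad r'=\tfrac{v}{v'}\,\bar u\cdot\gamma_s(s',t').
$$
This gives \eqref{map} and the value of $b$. The terms of first order in $1/v$ in all these equations are linear in $\gamma_t$ and $\gamma_{st}$, which proves the last assertion. Formula \eqref{frozen} holds because the derivatives of the chord length with respect to $s$ and $s'$ are $-r$ and $r'$.
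\end{proof}

The lemma remains true for a fixed iterate $S^q$, with $f_t^q$ in place of $f_t$ and with $\ell,b$ replaced by their sums over $q$ frozen impacts. It also remains true, with a new $Y$, after a change of the variables $z$ that depends smoothly on $c$. We only use changes that preserve area, so that \eqref{meas} keeps its form.

\begin{lemma}\label{fixed}
Suppose that in such variables $f_t^q(0)=0$ for all $t$ in an interval. Let $\ell,b,Y$ refer to $S^q$ and put $\cL(t)=\ell(0,t)$. Then
$$
b(0,t)=-\dot\cL(t),\qquad \dive Y(0,t)=\dot\cL(t).
$$
\end{lemma}

\begin{proof}
The first identity is \eqref{frozen} restricted to the curve $z=0$. At $z=0$ the derivatives $\partial z'/\partial t$ and $\partial t'/\partial z$ are $O(v^{-1})$, while $\partial(z',t',v')/\partial v=(0,0,1)+O(v^{-2})$. So the Jacobian of \eqref{map} equals $1+(\dive Y+\dot\cL)/v+O(v^{-2})$. By \eqref{meas} it also equals $(v/v')^2=1-2b/v+O(v^{-2})$.
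\end{proof}

Throughout the paper $1/\ep$ is the speed at the beginning of the period under consideration. As long as the impacts stay in a compact set as in Lemma \ref{exp}, we have $t'-t\ge c/v$ and $|\log(v'/v)|\le C(t'-t)$. Thus during one period $v$ is comparable to $1/\ep$ and there are $O(1/\ep)$ impacts. The positive constants $c,C$ and the symbols $O$, $o$ may depend on the table but not on the orbit, and $o$ refers to $\ep\to0$.

\section{Existence of accelerated motions}

This section is devoted to the following result.

\begin{teo}\label{main}
Let $a>0$ and $0<\sigma_0\le1$. Every $C^\infty$ neighbourhood of the static table $(\cos2\pi s,\sigma_0\sin2\pi s)$ contains a table with the following property. There are $\Lambda>1$, $c>0$ and a measurable set $\mathcal E\subset\Omega_0\times\R^2$ of initial conditions whose motions are complete and satisfy
\begin{equation}\label{growth}
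\lim_{t\to+\infty}\frac1t\log|u(t)|=\log\Lambda,
\end{equation}
and the Lebesgue measure of $\mathcal E\cap\{|u|\le R\}$ is at least $cR^{2-a}$ for all large $R$.
\end{teo}

We may assume $a\le1/100$. We fix an integer $N\ge4/a$ and put
$$
w=\ep^a .
$$
This will be the width of the ensemble. We first study moving ellipses and define the table. Then we follow the particles near the centre of an island, and finally through its separatrix.

\medskip
Consider the ellipses $\Gamma(s,\sigma)=(\cos2\pi s,\sigma\sin2\pi s)$, $0<\sigma<1$. We use the following classical facts \cite{Ta,PR}. The curves
$$
r=\sqrt{|\Gamma_s|^2-J^2},\qquad 0<J<2\pi\sigma,
$$
are invariant under the frozen map. The region that they fill has action-angle variables $(\theta,I)$, smooth in $\sigma$, where $I=\oint r\,ds>0$, $\theta\in\T$ vanishes at $s=0$, and $d\theta$ is proportional to $ds/r$ on each curve. In these variables the frozen map is $(\theta,I)\mapsto(\theta+\omega(I,\sigma),I)$. The rotation number $\omega$ takes all values in $(0,\frac12)$ and $\partial_I\omega<0$, so we may use $(\omega,\sigma)$ as independent variables.

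Take for a moment $\sigma=t$. There are smooth functions $W,K$ of $(\theta,I,t)$ such that $\alpha=I\,d\theta+dW+K\,dt$, and \eqref{frozen} becomes
$$
d(\ell-W\circ f+W)=I\,d\omega-(b-K\circ f+K)\,dt .
$$
The right-hand side has no $d\theta$ component. Hence, for a function $L(\omega,\sigma)$,
\begin{equation}\label{cob}
\ell=L+W\circ f-W,\qquad b=-L_\sigma+K\circ f-K,\qquad I=L_\omega .
\end{equation}
Thus $L$ is the mean length of the chords, that is, $-L$ is Mather's minimal average action. Define
$$
P=vI,\qquad \kappa=\frac LI-\omega .
$$
Then
\begin{equation}\label{dk}
vL=P(\kappa+\omega),\qquad d\kappa=\frac{L_\sigma}{I}\,d\sigma-\frac{L}{I^2}\,dI ,
\end{equation}
and in particular $\kappa_\omega>0$.

We claim that $\kappa_\sigma$ does not vanish identically on any strip $(0,\frac12)\times(\sigma_1,\sigma_2)$. Otherwise $\partial_\omega\log L$, and with it $L(\omega,\sigma)/L(\frac14,\sigma)$, would not depend on $\sigma$ there. But the rhombus joining the ends of the axes gives $L(\frac14,\sigma)=\sqrt{1+\sigma^2}$. On the other hand $L\to2$ as $\omega\to\frac12$, because $J\to2\pi\sigma$ and $d\theta$ concentrates on the orbit along the major axis. This proves the claim. So we can fix a point $(\omega_*,\sigma_*)$ at which $\kappa_\sigma\neq0$, with $\omega_*$ irrational and $\sigma_*$ as close to $\sigma_0$ as we wish.

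\begin{prop}\label{ell}
There is a compact neighbourhood $U$ of $(\omega_*,\sigma_*)$ with the following property. Suppose that during a part of the period the table is $\Gamma(s,\sigma(t))$, with $\sigma(t)$ monotone. Then, along every orbit and as long as $(\omega,\sigma)\in U$, the quantities $\log P$ and $\kappa$ vary by $O(\ep^{1/5})$.
\end{prop}

\begin{proof}
Put $\delta_n=\dot\sigma(t_n)/v_n$. These numbers do not change sign, and $\delta_{n+1}-\delta_n=O(\ep^2)$. By Lemma \ref{exp}, if $\varphi$ is $\log v$, $\log P$ or a smooth function of $(\omega,\sigma)$, then
$$
\varphi_{n+1}-\varphi_n=\delta_nG_\varphi(\theta_n,\omega_n,\sigma_n)+O(\ep^2),
$$
with a smooth $G_\varphi$ that does not depend on the law $\sigma(t)$. To compute the means $\overline G_\varphi$ with respect to $\theta$ we take $\sigma=t$. From \eqref{cob}, $\overline G_\sigma=L$ and $\overline G_{\log v}=-L_\sigma$. Now consider the loop on which $I,t,v$ are constant. By \eqref{exact}, the integral of $\lambda$ over its image is $vI$. Therefore
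\begin{align*}
0&=\oint(v'I'-vI)\,d\theta'+\oint(v'-v)\,dW'+\oint\Bigl(v'K'-\frac{v'^2-v^2}{2}\Bigr)dt'\\
&=I\,\overline G_{\log P}+\oint b\,d(W\circ f)+\oint(K\circ f-b)\,d\ell+O(\ep),
\end{align*}
where $W',K'$ are the values at the image point. By \eqref{cob} the last two integrals add up to $\oint(K\circ f)\,d(W\circ f)-\oint K\,dW=0$. So $\overline G_{\log P}=0$. It follows that $\overline G_I=IL_\sigma$, and \eqref{dk} gives $\overline G_\kappa=0$. Consequently $\overline G_\omega=-L\kappa_\sigma/\kappa_\omega$, which is not zero at $(\omega_*,\sigma_*)$.

Since $\omega_*$ is irrational, there is a trigonometric polynomial $\chi$ such that
$$
G_\omega(\theta,\omega,\sigma)+\chi(\theta+\omega)-\chi(\theta)
$$
has no zeros for $(\omega,\sigma)=(\omega_*,\sigma_*)$. Let $U$ be a closed disc around this point on which this remains true and $\kappa_\sigma\ne0$. Summing the increments of $\omega_n+\delta_n\chi(\theta_n)$ we get $\sum_{n\le j<n'}|\delta_j|\le C(|\omega_{n'}-\omega_n|+\ep)$. Applied to the first and last visits of $\omega_n$ to an interval $\mathcal I$, this gives
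\begin{equation}\label{sweep}
\sum_{n:\ \omega_n\in\mathcal I}|\delta_n|\le C(|\mathcal I|+\ep).
\end{equation}

Let $G$ be $G_{\log P}$ or $G_\kappa$ and let $M=\lceil\ep^{-2/5}\rceil$. For $j<M$ we have $\theta_{n+j}=\theta_n+j\omega_n+O(M^2\ep)$, while $\omega$ and $\sigma$ change by $O(M\ep)$. Shifting the index of summation by $j$ and averaging over $j$, we obtain
$$
\sum_n\delta_nG(\theta_n,\omega_n,\sigma_n)=\sum_n\frac{\delta_n}{M}\sum_{j=0}^{M-1}G(\theta_n+j\omega_n,\omega_n,\sigma_n)+O(M^2\ep).
$$
As $G$ is smooth with zero mean, the double sum is bounded by
$$
C\sum_{k\ge1}k^{-3}\sum_n|\delta_n|\min\Bigl\{1,\frac1{M\|k\omega_n\|}\Bigr\},
$$
where $\|\cdot\|$ is the distance to $\mathbb Z$. By \eqref{sweep}, the indices with $\|k\omega_n\|\le M^{-1/2}$ contribute $O(M^{-1/2}+k\ep)$ to the inner sum. The others contribute $O(M^{-1/2})$. So the variation is $O(M^{-1/2}+M^2\ep)=O(\ep^{1/5})$.
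\end{proof}

We can now describe the loop. Near $(\omega_*,\sigma_*)$ the functions $(\omega,\kappa)$ are coordinates. Choose a small rectangle $[\omega^-,\omega^+]\times[\kappa^-,\kappa^+]$ in the interior of $U$, where $\omega^\pm$ are rational with even denominators in lowest terms. We run through its vertices in the order
\begin{equation}\label{loop}
(\omega^-,\kappa^+)\to(\omega^-,\kappa^-)\to(\omega^+,\kappa^-)\to(\omega^+,\kappa^+)\to(\omega^-,\kappa^+).
\end{equation}
Each vertex determines a value of $\sigma$, and $\sigma$ is strictly monotone along each side. Put
\begin{equation}\label{Lambda}
\Lambda=\frac{(\kappa^++\omega^-)(\kappa^-+\omega^+)}{(\kappa^-+\omega^-)(\kappa^++\omega^+)} .
\end{equation}
All four factors are positive, and the numerator exceeds the denominator by $(\kappa^+-\kappa^-)(\omega^+-\omega^-)$. So $\Lambda>1$.

Fix one of the numbers $\omega^\pm$. Let $q$ be its denominator and $I=I_0(\sigma)$ its invariant curve. On this curve let $\theta(s,\sigma)$ be the angle variable and $\psi(s,\sigma)$ the angle between the chord and the tangent. With $\mathbf n$ the outer unit normal of the ellipse, consider the curves
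\begin{equation}\label{pert}
\Gamma(s,\sigma)+\mu\,\frac{V(\theta(s,\sigma))}{2q\sin\psi(s,\sigma)}\,\mathbf n(s,\sigma),\qquad V(x)=1-\cos2\pi qx,\qquad \mu=\nu^2 .
\end{equation}
We divide the period into four equal stages, one for each arrow in \eqref{loop}, and define the table as follows.
\begin{itemize}
\item In the first and third stages it is \eqref{pert}, built with $\omega^-$ and $\omega^+$ respectively. First $\nu$ increases from $0$ to $\nu_0$ with $\sigma$ fixed. Then $\sigma$ moves to its next value with $\nu=\nu_0$. Then $\nu$ decreases to $0$ with $\sigma$ fixed.
\item In the second and fourth stages it is $\Gamma(s,\sigma(t))$, and $\sigma$ moves monotonically to its next value.
\end{itemize}
All transitions are affine copies of one monotone $C^\infty$ step function, and near the ends of each stage the table is an ellipse at rest. If $\sigma_*$ is close to $\sigma_0$, the rectangle is small, and then $\nu_0>0$ is small, we obtain a table in the prescribed neighbourhood. Below we reduce $\nu_0$ finitely many times, in a way that depends only on $N$ and on the rectangle.

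In the first and third stages we work with $S^q$ and with the variables $z=(x,y)=(\theta,I_0(\sigma)-I)$. The letters $\ell,b,Y$ will refer to $S^q$, and $F=f^q$. This map is exact, depends smoothly on $(\mu,\sigma)$, and has the form
\begin{equation}\label{pend}
x'=x+\beta y+O(y^2+\mu),\qquad y'=y-\mu V'(x)+O(\mu|y|+\mu^2),
\end{equation}
where $\beta=-q\,\partial_I\omega(I_0,\sigma)>0$. Only the term $-\mu V'$ needs an explanation; it is the usual Melnikov term \cite{PR}. Apply \eqref{frozen} with $\mu$ in the role of $t$. For $\mu=y=0$ the orbit is a closed polygon. A normal displacement of a vertex changes its perimeter at the rate $2\sin\psi$, and $V$ has period $1/q$, so $b=-V(x)$. The differential of \eqref{frozen}, evaluated on $(\partial_\mu,\partial_\theta)$, then gives $\partial_\mu I'=-\partial_\theta b=V'$. We also note from \eqref{cob} that
\begin{equation}\label{ponc}
\ell=qL(\omega^\pm,\sigma)\qquad\text{for }\mu=y=0 .
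\end{equation}
The implicit function theorem, applied to $x'-x=0$ and $(y'-y)/\mu=0$, yields $2q$ fixed points $(j/2q,0)+O(\mu)$ of $F$, smooth in $(\mu,\sigma)$ up to $\mu=0$. We call them \emph{centres} for $j$ even and \emph{saddles} for $j$ odd.

We now replace the map by a more convenient one and check afterwards that the orbits remain where the replacement is legitimate. Here the substitute is a Hamiltonian flow. In variables $\zeta=(x,\eta)$ we write $X_H=(\partial_\eta H,-\partial_xH)$ and denote by $\phi_H^\tau$ the flow of $X_H$. Part (i) of the next lemma is well known \cite{BG}.

\begin{lemma}\label{interp}
Let $F_\delta=\mathrm{id}+\delta X_{H^0}+O(\delta^2)$ be exact area-preserving maps defined near a compact disc or annulus, smooth in $\zeta$, in $\delta\ge0$ and in further parameters ranging in a compact set.
\begin{itemize}
\item[(i)] There is $H=H^0+O(\delta)$, smooth in all variables, with $F_\delta=\phi_H^\delta+O(\delta^N)$.
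\item[(ii)] In the case of a disc centred at $0$, suppose that $F_\delta(0)=0$ and $H^0(0)=0$ identically. Then, for $\delta$ small, we can take $H=O(|\zeta|^2)$ and $F_\delta=\phi_H^\delta+O(\delta^N|\zeta|^N)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\phi_H^{-\delta}\circ F_\delta=\mathrm{id}+\delta^kZ+O(\delta^{k+1})$, as is the case for $H=H^0$ and $k=2$. Exactness implies $Z=X_{H^1}$ for some $H^1$, and replacing $H$ by $H+\delta^{k-1}H^1$ raises $k$ by one. This proves (i).

In case (ii) every $Z$ vanishes at $0$, so we can keep $H=O(|\zeta|^2)$. The $N$-jets of area-preserving maps fixing $0$ form a Lie group. Its Lie algebra consists of the fields $X_\Pi$, with $\Pi$ a polynomial having terms of degrees $2,\dots,N+1$. The exponential is a local diffeomorphism, so for $\delta$ small the jet of $F_\delta$ is $\exp X_\Pi$, with $\Pi$ small and smooth in all parameters. If $\Theta$ is the Taylor polynomial of $H$ of degree $N+1$, then $\Pi-\delta\Theta=O(\delta^N)$ by (i). Replace $H$ by $H-\Theta+\Pi/\delta$. Then $\delta^{-N}(F_\delta-\phi_H^\delta)$ is still smooth, and its $N$-jet at $\zeta=0$ vanishes.
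\end{proof}

Consider one of the centres and translate it to $z=0$. In the variables $\zeta=(x,\eta)=(x,y/\nu)$ the map \eqref{pend} satisfies the hypotheses of Lemma \ref{interp}(ii), with $\delta=\nu$ and $H^0=\frac12\beta\eta^2+V(x)$. For $\nu_0$ small the resulting $H$ has a nondegenerate minimum at $0$. Let $\cA(\zeta,\nu,\sigma)$ be the area enclosed by the level curve of $H$ through $\zeta$. By the Morse lemma with parameters, near $0$ it is a smooth function of $(H,\nu,\sigma)$ with $\partial\cA/\partial H>0$, and it is comparable to $|\zeta|^2$. The flow of $\cA$ has period one. So
$$
\xi=\int_0^1e^{-2\pi i\tau}\,x(\phi_\cA^\tau\zeta)\,d\tau
$$
satisfies $\xi\circ\phi_\cA^\tau=e^{2\pi i\tau}\xi$ and has invertible differential at $0$. It is therefore a complex coordinate on a disc $\{\cA\le2\cA_0\}$, with $\cA_0>0$ independent of $(\nu,\sigma)$. In this coordinate
\begin{equation}\label{rot}
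\phi_H^\nu(\xi)=e^{2\pi i\vartheta}\xi,\qquad\vartheta=\nu\,\partial H/\partial\cA .
\end{equation}
The last condition on $\nu_0$ is that $\vartheta\le1/8$. The table is now fixed. We denote by $Q(z,t)=\nu\cA$ the enclosed area in the variables $z$, and by $\cL(t)$ the perimeter of the central periodic orbit.

\begin{prop}\label{centre}
Fix $C_0$. Consider a piece of orbit of $S^q$, within the first or third stage, along which $\nu\ge w$, $\cA\le\cA_0$ and $Q\le C_0w$. Then $\ep vQ$ varies by $O(w^{3/2})$ and $\log(v\cL)$ varies by $O(w^{1/2})$.
\end{prop}

\begin{proof}
In the region considered $\nu|\zeta|^2=O(w)$, hence $\nu|\zeta|=O(w^{1/2})$. By construction $|\dot\mu|+|\dot\sigma|\le C\nu$. Using this, \eqref{ponc} and Lemmas \ref{exp} and \ref{fixed}, we get
\begin{equation}\label{near}
\ell=\cL+O(\nu|\zeta|),\qquad b=-\dot\cL+O(\nu|\zeta|),\qquad \dive Y=\dot\cL+O(\nu|\zeta|).
\end{equation}
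So $\log(v\cL)$ changes by $O(\ep w^{1/2})$ at each step, which proves the second assertion.

For the first one, note that $d_zQ=\nu\cA_x\,dx+\cA_\eta\,dy$ and
$$
\partial_tQ=\dot\nu\,(\cA-\eta\cA_\eta+\nu\cA_\nu)+\nu\dot\sigma\cA_\sigma .
$$
Thus the first derivatives of $Q$ in $(z,t)$ are $O(1)$ and the second ones are $O(1/w)$. Since $\nu$ is nonnegative with bounded second derivative, $|\dot\nu|\le C\sqrt\nu$, and so $\partial_tQ=O(\sqrt\nu\,|\zeta|^2)$. By Lemma \ref{interp}(ii), $F$ differs from $\phi_H^\nu$, which preserves $Q$, by $O(w^{N/2})=O(\ep^2)$. Then \eqref{map} gives
\begin{equation}\label{Xi}
v'Q(z',t')-vQ(z,t)=\Xi+O(\ep/w),\qquad \Xi=bQ+d_zQ(Y)+\ell\,(\partial_tQ)\circ\phi_H^\nu .
\end{equation}
As a function of $(\zeta,t)$, $\Xi$ is smooth with bounds independent of $\ep$.

Denote by $\langle\cdot\rangle$ the mean along the flow on a curve $\{Q=Q_0\}$, that is, the integral with respect to arc length divided by $|\nabla_zQ|$. The area of $\{Q\le Q_0\}$ is $Q_0$ for every $t$, so $\langle\partial_tQ\rangle=0$. By the divergence theorem, $\langle d_zQ(Y)\rangle=\int_{\{Q\le Q_0\}}\dive Y$. The terms containing $\dot\cL$ in \eqref{near} cancel, and we are left with
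$$
\langle\Xi\rangle=O(Q_0w^{1/2})+O(\nu^{3/2}|\zeta|^3)=O(w^{3/2}).
$$

Cut the orbit into blocks of $M=\lceil w^{-3}\rceil$ steps, and freeze $t$ at the beginning of a block. In the variables $\zeta$, each step of the block differs from the frozen map \eqref{rot} by $O(M\ep)$. The first $M$ iterates of \eqref{rot} have Lipschitz constant $O(M)$. So the block stays within $O(M^3\ep)=O(w^2)$ of an orbit of \eqref{rot}. The Fourier coefficients of $\tau\mapsto\Xi(e^{2\pi i\tau}\xi)$ are $O(k^{-4})$. For $|k|\ge4$ they are even $O(|\xi|^4k^{-4})$, because the Taylor polynomial of degree three has no such harmonics. In the mean of $\Xi$ over $M$ iterates of \eqref{rot}, the harmonics with $0<|k|\le1/(2\vartheta)$ contribute $O(1/(M\nu))=O(w^2)$. Those with $|k|>1/(2\vartheta)\ge4$ contribute $O(|\xi|^4\nu^3)=O(w^2)$. Hence the mean of $\Xi$ over a block is $O(w^{3/2})$. Summing \eqref{Xi} over $O(1/\ep)$ steps, with $O(M)$ for a last incomplete block, we conclude.
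\end{proof}

It remains to follow the particles while the islands are born and while they disappear. We return to the variables of \eqref{pend}. Here the orbits that come too close to a saddle must be discarded. To make their measure small enough we have to locate the moving saddle to first order in $1/v$.

Let $z^h(t)$ be a saddle, at a time when $\mu>0$. By \eqref{pend}, $|\det(DF-\mathrm{Id})|$ is comparable to $\mu$ at this point. Define
\begin{equation}\label{zstar}
z^*(t,v)=z^h+v^{-1}z^c,\qquad (DF-\mathrm{Id})z^c=\ell\,\dot z^h-DF\,Y,
\end{equation}
where $DF,\ell,Y$ are evaluated at $z^h(t)$. Then $z^c=O(\mu^{-1})$ and $\dot z^c=O(\mu^{-2})$. Let $B$ be the set of impacts $(z,t,v)$ with $\mu(t)>0$ such that
$$
|z-z^*(t,v)|\le v^{-7/4}
$$
for one of the saddles. With respect to \eqref{meas}, for every integer $k$,
\begin{equation}\label{small}
\operatorname{meas}\bigl(B\cap\{k\le t\le k+1,\ v\ge R\}\bigr)\le C\int_R^\infty v^2v^{-7/2}\,dv\le CR^{-1/2}.
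\end{equation}

We now use the fixed scale $w$. Put $\zeta=(x,\eta)=(x,y/w)$, $m=\mu/w^2$ and
$$
H^0(\zeta,m)=\tfrac12\beta\eta^2+mV(x),\qquad A(\cH,m)=2\int_0^1\sqrt{\tfrac2\beta\bigl(\cH-mV(x)\bigr)_+}\;dx .
$$
The function $A$ is the area of $\{H^0\le\cH\}$, and it is continuous for $\cH,m\ge0$.

\begin{prop}\label{cross}
Fix $C_1$. Consider a piece of orbit of $S^q$, within the first or third stage, during which $\sigma$ is constant, $\mu$ is monotone and $m\le C_1$. Suppose that it starts with $|\eta|\le C_1$ and does not meet $B$. Then $\log v$ and $A(H^0(\zeta,m),m)$ vary by $o(1)$.
\end{prop}

\begin{proof}
Since $b=O(|\dot\mu|)$, the variation of $\log v$ is $O(w^2+\ep)$. We divide the proof of the other assertion into four steps.

\smallskip
\emph{Step 1: the increments.} In the variables $\zeta$, Lemma \ref{interp}(i) applies to $F$ with $\delta=w$ and $m$ as a parameter. Let $H=H^0+O(w)$ be the resulting function and $H_n$ its value at the $n$-th point. The numbers
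\begin{equation}\label{dn}
d_n=m_{n+1}-m_n=\frac{\ell(z_n,t_n)\,\dot\mu(t_n)}{v_nw^2}+O(\ep^2w^{-2})
\end{equation}
do not change sign. As $Y=O(|\dot\mu|)$, we have $\zeta_{n+1}=F(\zeta_n)+O(w|d_n|+\ep^2/w)$. Therefore, as long as $\eta$ stays in a fixed bounded interval,
$$
H_{n+1}-H_n=\bigl(V(x_n)+O(w)\bigr)d_n+O(\ep^{3/2}).
$$
In particular
\begin{equation}\label{lip}
|H_n-H_{n'}|\le3|m_n-m_{n'}|+o(1),
\end{equation}
which shows that $\eta$ does stay in a bounded interval determined by $C_1$. By \eqref{ponc} and \eqref{dn}, $d_{n+j}=(1+O(w))d_n+O(\ep^{3/2})$ for $j\le w^{-2}$. So, over a block of $k\le w^{-2}$ steps on which $V(x_j)$ has mean $\overline V$, the increments of $H$ and $m$ satisfy
\begin{equation}\label{block}
\Delta H=\bigl(\overline V+O(w)\bigr)\Delta m+O(k\ep^{3/2}),\qquad \Delta m=O(\ep w^{-4}).
\end{equation}

\emph{Step 2: passage to the limit.} Suppose that the assertion fails for a sequence of pieces with $\ep\to0$. By \eqref{lip} and the Ascoli--Arzel\`a theorem we may assume that the ranges of $m$ converge to an interval, and that $H_n=\cH(m_n)+o(1)$ uniformly for a Lipschitz function $\cH\ge0$. On that interval $0\le\cH'\le2$, because $0\le V\le 2$. We reach a contradiction if we prove that $A(\cH(m),m)$ is constant there.

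Where $m>0$ and $\cH(m)\notin\{0,2m\}$, the corresponding orbits of the pendulum $H^0$ are periodic, with locally bounded period $\tau$. During a block of $\lfloor\tau/w\rfloor$ steps we have $\zeta_{j+1}=\zeta_j+wX_{H^0}(\zeta_j)+O(w^2)$ with $m$ frozen. So $\overline V$ differs by $O(w)$ from the time mean $\langle V\rangle$ on the pendulum orbit, and \eqref{block} gives $\cH'=\langle V\rangle$. Since $\partial_mA=-\langle V\rangle\,\partial_\cH A$, the function $A(\cH(m),m)$ is locally constant on this set. The sets $\{\cH=0\}$ and $\{\cH=2m\}$ are connected, by monotonicity, and $A=0$ on the first one. By continuity it is enough to show that the second one has no interior.

Assume then that $\cH=2m$ on $[m^-,m^+]$ with $0<m^-<m^+$, and consider only the indices with $m_n$ in this interval. Put
$$
g_n=H_n-2m_n=o(1),\qquad T_n=-\log\max\{|g_n|,w\}.
$$
Thus $T_n\to\infty$ uniformly, and $T_n\le\log(1/w)$.

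\smallskip
\emph{Step 3: leaving the saddles.} We claim that there are $C_2,c_2>0$ such that on the block of $k=\lceil C_2T_n/w\rceil$ steps starting at $n$ we have
\begin{equation}\label{leave}
\overline V\le2-c_2/T_n .
\end{equation}
Suppose that the whole block stays within a small fixed distance $\rho$ of the set $\{V=2,\ \eta=0\}$. Since the steps are $O(w)$, it stays near a single saddle. Let $e_j=z_j-z^*(t_j,v_j)$. The choice \eqref{zstar} cancels the terms of order $\ep$ in \eqref{map}, so that
$$
e_{j+1}=F(z_j)-F\bigl(z^*(t_j,v_j)\bigr)+O\bigl(\ep|e_j|+\ep^2\mu^{-2}\bigr),
$$
with $F$ taken at time $t_j$. Let $\hat e_j$ be the vector $e_j$ in the variables $\zeta$. In these variables $z^*$ is $O(w)$-close to the saddle of the pendulum. Hence
$$
\hat e_{j+1}=(\mathrm{Id}+w\mathsf M)\hat e_j+O\bigl(w(\rho+w)|\hat e_j|\bigr)+O(\ep^2w^{-5}),
$$
where $\mathsf M$ is the linearization of $X_{H^0}$ at that saddle for $m=m_n$, with eigenvalues $\pm2\pi q\sqrt{\beta m_n}$. Use the maximum norm in a basis of unit eigenvectors, and let $\mathsf e_i$ be the largest norm of $\hat e_j$ within $i$ steps of the middle of the block. We estimate the stable component from the preceding step and the unstable one from the following step. If $\rho$ is small enough, this gives $\mathsf e_i\le(1-cw)\mathsf e_{i+1}+C\ep^2w^{-5}$. Iterating,
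\begin{equation}\label{upper}
\mathsf e_0\le C\exp(-cC_2T_n)+C\ep^2w^{-6},
\end{equation}
where $\rho,c,C$ do not depend on $C_2$.

On the other hand, the orbit avoids $B$, so $\mathsf e_0\ge c\ep^{7/4}\ge cw^{2/a}$. In particular the last term of \eqref{upper} is $o(\mathsf e_0)$. Moreover $|g_n|\le C(\mathsf e_0+w)$, because $H=2m+O(w)$ at $z^*$ and $g$ varies by less than $w$ on the block. These two lower bounds give $\mathsf e_0\ge c\exp(-2T_n/a)$, which contradicts \eqref{upper} if $C_2$ is large.

So some point of the block is at distance at least $\rho$ from $\{V=2,\ \eta=0\}$. As $\frac12\beta\eta^2=m(2-V)+o(1)$, we have $2-V\ge c$ at this point and at $c/w$ neighbouring points of the block. This proves \eqref{leave}.

\smallskip
\emph{Step 4: conclusion.} Let $\Psi(g)=-\int_0^g\log\max\{|\tau|,w\}\,d\tau$. Cut the part of the orbit with $m_n\in[m^-,m^+]$ into consecutive blocks as in Step 3, discarding a last incomplete one. They have at most $w^{-2}$ steps, and on each of them $T_n/2\le\Psi'(g)\le2T_n$. By \eqref{block}, \eqref{leave} and $wT_n=o(1)$, the increment of $\Psi(g)$ on a block is
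$$
\Delta\Psi=-c_n\,\Delta m+O\bigl(k\ep^{3/2}\log(1/w)\bigr)\qquad\text{with } c_n\ge c_2/4 .
$$
The increments $\Delta m$ have one sign and the errors add up to $o(1)$. So $\Psi(g)$ changes in total by at least $c_2(m^+-m^-)/4-o(1)$. This is impossible, since $|\Psi(g)|\le|g|(1-\log|g|)=o(1)$.
\end{proof}

We can now put the four stages together.

\begin{proof}[Proof of Theorem \ref{main}]
At $t=0$ the table is the ellipse of the vertex $(\omega^-,\kappa^+)$, at rest. For a large $v_*$, let $\mathcal D$ be the set of initial conditions whose chord lies in the domain of $(\theta,I)$ and which satisfy
$$
v\ge v_*,\qquad|\kappa-\kappa^+|\le v^{-a}.
$$
We follow one of these motions for a period, assuming that it does not meet $B$. While the table is at rest $v$ and $I$ are constant, so the stages can be treated separately. At the ends of the stages put
$$
D=P^2|\kappa-\bar\kappa|,
$$
where $\bar\kappa\in\{\kappa^-,\kappa^+\}$ is the value at the current vertex. Initially $D=O(w\ep^{-2})$. We show that each stage changes $D$ by $o(w\ep^{-2})$, and we compute its effect on $P$.

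In the second and fourth stages we apply Proposition \ref{ell}. The orbit cannot leave $U$: since $\kappa_\omega>0$ and $\kappa=\bar\kappa+o(1)$, the point $(\omega,\sigma)$ stays $o(1)$-close to a side of the rectangle. As $\ep^{1/5}=o(w)$, the assertion on $D$ follows, and $P$ is multiplied by $1+o(1)$.

At the ends of the first and third stages, \eqref{dk} gives
\begin{equation}\label{D}
D=(vL)\,(v|y|)\,\bigl(1+O(|y|)\bigr),\qquad L=L(\omega^\pm,\sigma).
\end{equation}
Such a stage begins with $y=O(w)$, $m=0$ and $A=2|y|/w$. Let $K_0\ge1$ be a large constant. By Proposition \ref{cross}, $A$ and $\log v$ vary by $o(1)$ until $\nu$ reaches $K_0w$. At that moment the area inside the separatrices of $H^0$ is proportional to $K_0$, while $A$ is bounded independently of $K_0$. So the point is close to one of the $q$ centres. Comparing the two scalings, we find
\begin{equation}\label{match}
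qQ=wA+o(w).
\end{equation}
From then on Proposition \ref{centre} applies. Its conclusion keeps $Q$ below $\frac12C_0w$ for a constant $C_0$ that does not depend on $K_0$. We choose $K_0\ge C_0/\cA_0$, so that $\cA=Q/\nu\le\frac12\cA_0$ while $\nu\ge K_0w$. By induction on the steps, the hypotheses of the proposition persist until $\nu$ is back at $K_0w$. There \eqref{match} holds again, and Proposition \ref{cross} takes us to the end of the stage, where $A=2|y|/w$. At both junctions $\cL=qL+o(1)$ by \eqref{ponc}. Altogether $v|y|$ changes by $o(w/\ep)$ and $vL$ is multiplied by $1+o(1)$. By \eqref{D} the assertion on $D$ holds. By \eqref{dk}, $P(\kappa+\omega)$ is multiplied by $1+o(1)$.

Thus, up to factors $1+o(1)$, the first stage multiplies $P$ by $(\kappa^++\omega^-)/(\kappa^-+\omega^-)$ and the third one by $(\kappa^-+\omega^+)/(\kappa^++\omega^+)$. The product is \eqref{Lambda}. Since $I$ returns to its initial value up to $O(w)$, at time $t=1$ we have
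\begin{equation}\label{cycle}
v(1)=(\Lambda+o(1))\,v(0),\qquad|\kappa(1)-\kappa^+|\le(\Lambda^{-2}+o(1))\,v(0)^{-a}.
\end{equation}
Now $\Lambda^{-2}<\Lambda^{-a}$. So, if $v_*$ is large, the state at time $1$ lies again in $\mathcal D$ and $v(1)\ge\Lambda^{1/2}v(0)$.

Let $\mathcal E$ be the set of points of $\mathcal D$ whose motion never meets $B$. For them the argument can be repeated in every period. The impacts stay in a compact set as in Lemma \ref{exp}, so the motion is complete. By \eqref{cycle}, $v(k+1)/v(k)\to\Lambda$, and \eqref{growth} follows because the speeds within one period are comparable.

Finally, suppose that a motion starting in $\mathcal D$ meets $B$ for the first time during $[k,k+1]$. The previous estimates hold up to that impact, so it takes place with $v\ge cv_*\Lambda^{k/2}$. The map sending the initial condition to this impact is injective and preserves measure. By \eqref{small},
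$$
\operatorname{meas}(\mathcal D\setminus\mathcal E)\le C\sum_{k\ge0}\bigl(v_*\Lambda^{k/2}\bigr)^{-1/2}<\infty .
$$
In the ellipse at rest a flight lasts $\ell/v$. So by \eqref{meas} the measure of $\mathcal D\cap\{v\le R\}$ is at least $c\int_{v_*}^Rv^{1-a}dv$, and the theorem follows.
\end{proof}

In terms of a gas of independent particles, the result reads as follows.

\begin{cor}\label{cr}
For the table constructed above:
\begin{itemize}
\item If the initial conditions are distributed with an almost everywhere positive probability density $\varrho$, for instance a Maxwellian one, then \eqref{growth} holds with positive probability. The contribution of $\mathcal E$ to the mean energy satisfies
$$
\liminf_{t\to+\infty}\frac1t\log\int_{\mathcal E}\tfrac12|u(t)|^2\varrho\,dX\,du\ \ge\ 2\log\Lambda .
$$
\item For every $v>0$ there is a motion with constant speed $v$.
\end{itemize}
\end{cor}

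\begin{proof}
If $1<\Lambda_1<\Lambda$, then $\Lambda_1^{-2t}|u(t)|^2\to\infty$ on $\mathcal E$, and Fatou's lemma gives the first assertion. By central symmetry, $s=0,\frac12$ correspond to $\theta=0,\frac12$. Since $q$ is even, $V$ and $V'$ vanish there. So by \eqref{pert} the boundary passes at all times through $(\pm1,0)$ with a vertical tangent, and a particle moving along the horizontal axis keeps its speed.
\end{proof}

\begin{remark}
All of $\mathcal D$ is accelerated, except for a set of finite measure. However, the proportion of $\mathcal D$ among the states with speed at most $R$ decays like $R^{-a}$. We do not know whether a smooth convex table can accelerate a fixed positive proportion of all fast particles forever.
\end{remark}

\end{document}
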